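\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem*{thm-no-num}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Zh}{\ZZ[\tfrac12]}
\newcommand{\Zt}{\ZZ_{(2)}}

\begin{document}
\title[The Chow ring of the stack of curves of genus five]{The integral Chow ring of the stack of smooth curves of genus five}
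\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Chow ring with integral coefficients of the moduli stack of smooth complex curves of genus five. It has seven generators, and we give the relations explicitly at every prime.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
\noindent
The study of the Chow ring of the moduli space of curves began with Mumford \cite{Mum}. With rational coefficients, this ring has been determined in genus at most $9$ in \cite{Mum,Fab90,Iza,PV,CL}. Equivariant intersection theory \cite{Tot,EG} refines it to a ring $A^*(\cl{M}_g)$ with integral coefficients, which is non-zero in infinitely many degrees and is much less understood.

Vistoli computed $A^*(\cl{M}_2)$ in \cite{Vis}. The stack $\cl{H}_g$ of hyperelliptic curves was treated by Edidin and Fulghesu \cite{EF} for $g$ even and by Di Lorenzo \cite{DL} for $g$ odd. In genus three, the non-hyperelliptic locus was treated in \cite{DLFV} and the stack of stable curves, with $6$ inverted, in \cite{Per}. The ring $A^*(\cl{M}_3)$ was found only recently, by Bishop \cite{Bis}. To our knowledge, the literature contains no computation of $A^*(\cl{M}_g)$ with $g>3$.

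In this paper we compute $A^*(\cl{M}_5)$ over $\CC$. Let $\pi:\cl{C}\to\cl{M}_5$ be the universal curve, $\omega$ its dualizing sheaf and $\EE=\pi_*\omega$ the Hodge bundle. We write $a,b,c,d,e$ for the Chern classes $\lambda_1,\dots,\lambda_5$ of $\EE$, and we set
\begin{gather*}
q=c_2(\Sym^2\EE-\pi_*\omega^{2})\in A^2(\cl{M}_5),\qquad \eta=[\cl{H}_5]\in A^3(\cl{M}_5),\\
\theta=q-29a^2,\qquad \beta=b+a^2,\qquad \gamma=c+a^3,\qquad \Delta=e^2+bce+c^2d+a^2d^2 .
\end{gather*}

\begin{thm-no-num}
The ring $A^*(\cl{M}_5)$ is generated by $a,b,c,d,e,q,\eta$. A polynomial in these classes with integer coefficients vanishes if and only if it vanishes in both of the following rings.
\begin{enumerate}
\item[(i)] $A^*(\cl{M}_5)\otimes\Zh$ is the quotient of $\Zh[a,\theta,\eta]$ by the ideal generated by
\begin{gather*}
15\theta,\quad 3a\theta,\quad 55\eta-341a^3-a\theta,\\
11a\eta,\quad a^2(\theta+11a^2),\quad 3\theta\eta,\quad \eta(\eta-a^3).
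\end{gather*}
In this ring we have
\[2b=a^2+10\theta,\quad 4c=106a^3-17\eta,\quad d=4\theta^2+3a^4+4a\eta,\quad e=a^5-2a^2\eta.\]
\item[(ii)] $A^*(\cl{M}_5)\otimes\Zt$ is the quotient of $\Zt[a,b,c,d,e,q,\eta]$ by the ideal generated by the fourteen elements
\begin{equation}\tag{A}
\begin{gathered}
4(a^2-2b),\quad 2(q-2b-28a^2),\\
4(10c-3ab),\quad 2\eta-62(a^3-ab-2c),\\
4b^2,\quad q^2,\quad a(\gamma-\eta),\quad 8d-q\beta-2a\eta,\\
4bc,\quad 4e,\quad 4ad-q\gamma-2a^2\eta,\\
a(e+ad+a^3\beta+a^2\eta),\quad q(e+ad)-4cd,\quad 2\Delta,
\end{gathered}
\end{equation}
and by the products of $\eta$ with the seven elements
\begin{equation}\tag{B}
4a,\quad 4b,\quad q-2a^2,\quad 2(c-ab),\quad \eta-\gamma,\quad d+a^2\beta,\quad e+a^2\eta .
\end{equation}
\end{enumerate}
\end{thm-no-num}
\noindent
In particular, the torsion primes are $2,3,5,11$, and every positive power of $\lambda_4$ has order exactly $2640$ (corollary \ref{cor:groups}).

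As in the rational computation (see \cite[3.10]{PV}), we cut $\cl{M}_5$ into the loci of hyperelliptic curves, of trigonal curves and of complete intersections of three quadrics in $\PP^4$. The ring of the first locus is given by \cite{DL}. The main difficulty is the third locus, at the prime $2$.

This locus is the quotient of an open subset of a representation. In such a situation the relations are usually found by pushing forward all cycles from an envelope of the discriminant, as in \cite{Vis,EF,DL,DLFV}. We do not construct an envelope for the discriminant of nets of quadrics. Instead, we first prove that all relations lie in an explicit ideal $J$, by means of five test homomorphisms. Once this is known, a relation can be recognized as a generator of $J$ from one or two of its coefficients, and several of the relations we need come from Steenrod operations. This makes it possible to do the whole computation by hand.

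Detecting classes on finite subgroups is an idea that goes back to Quillen \cite{Qui}, and a test family is used in \cite{Bis} to glue strata. Two of our tests are restrictions to groups of automorphisms. Two more use groups that need not act on any smooth curve, but are generated by automorphisms of different curves (lemma \ref{lm:fixed}). The last one comes from the theta group of an elliptic quartic. To add the hyperelliptic locus at the prime $2$ we use the patching argument of \cite{DLV}, for a normal bundle whose top Chern class is a zero-divisor only in degree zero, as in \cite{Bis}.

\subsection*{Description of contents}
In section \ref{sec:prelim} we describe the three strata. In section \ref{sec:gen} we find the generators and the relations of low degree. Section \ref{sec:two} contains the computation for complete intersections with $\Zt$-coefficients. Part (i) of the theorem is proved in section \ref{sec:odd}, and part (ii) in section \ref{sec:end}.

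We work over $\CC$ and use freely the basic results of \cite{EG}. A class and its restrictions are denoted by the same letter, and sums and products of bundles are taken in $K$-theory. We write $c_\bullet$ for the total Chern class and $p_k$ for the $k$-th power sum of the Chern roots. The bundle $\PP(E)$ parametrises rank one quotients of $E$.

\section{Preliminaries on $\cl{M}_5$}\label{sec:prelim}
\noindent
Write $\cl{M}=\cl{M}_5$, $\cl{H}=\cl{H}_5$ and $\cl{N}=\cl{M}\setminus\cl{H}$. Let $i:\cl{T}\hookrightarrow\cl{N}$ be the divisor of trigonal curves, and let $\cl{U}=\cl{N}\setminus\cl{T}$. In this section we recall the rational Chow ring and restrict our classes to the strata.

\subsection{Known relations}
Put $\psi=c_1(\omega)$, $\kappa_k=\pi_*\psi^{k+1}$ and $\EE_2=\pi_*\omega^2$. Let $q_1,q,r$ be the first three Chern classes of $\cl{Q}=\Sym^2\EE-\EE_2$. Over $\cl{N}$, the class $\cl{Q}$ is the rank $3$ bundle of quadrics containing the canonical curve.

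We have $A^1(\cl{M})=\ZZ a$ by \cite{AC}. By \cite{Mum,HM} we have $\kappa_1=12a$, $c_1(\EE_2)=13a$ and $[\cl{T}]=8a$. In particular $q_1=-7a$. By \cite{Iza,Fab99}, the rational Chow ring is $\QQ[a]/(a^4)$, with $\kappa_2=10a^2=20b$ and $\kappa_3=6a^3=40c$. Grothendieck--Riemann--Roch gives $p_2(\EE_2)=\kappa_2$ rationally. The Porteous formula for the hyperelliptic Weierstrass points \cite[\S7]{Mum} gives
\[12\eta=\pi_*c_4(\EE-\omega-\omega^2)=31\kappa_3-15a\kappa_2+7b\kappa_1-24c.\]
Therefore, in $A^*(\cl{M})\otimes\QQ$,
\begin{equation}\label{eq:rat}
b=\tfrac12a^2,\qquad q=29a^2,\qquad c=\tfrac{3}{20}a^3,\qquad \eta=\tfrac{31}{5}a^3\neq0 .
\end{equation}

\subsection{Complete intersections}
Let $E$ and $Q$ be vector spaces of dimension $5$ and $3$. Let $G\subset\GL(E)\times\GL(Q)$ be the subgroup of pairs with equal determinants, and let $U\subset\mathrm{Hom}(Q,\Sym^2E)$ be the open subset of nets that cut out a smooth curve in $\PP(E)$. By adjunction, the dualizing sheaf of this curve is $\OO(1)\otimes\det E\otimes\det Q^{-1}$. Hence $\cl{U}=[U/G]$, with $E$ and $Q$ corresponding to $\EE$ and $\cl{Q}$. It follows that $A^*(\cl{U})$ is a quotient of
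\[A^*_G=\ZZ[a,b,c,d,e,q,r],\]
and that $q_1=a$ on $\cl{U}$.

\subsection{Trigonal curves}\label{ss:trig}
The stack $\cl{T}$ is smooth, and it is the stack of triple covers $f:C\to P$ of a rational curve by a curve of genus five \cite{BV}. The bundle $\cl{E}=\ker(f_*\omega_C\to\omega_P)$ has splitting type $(2,1)$. Thus $P=\PP(V)$ for a rank two bundle $V$, and there is an extension
\[0\longrightarrow T_P\otimes M\longrightarrow\cl{E}\longrightarrow\OO_P(1)\longrightarrow0,\]
with $M$ a line bundle on $\cl{T}$. The canonical curve lies on the cubic scroll $\cl{S}=\PP(\cl{E})$, where it is cut out by a section of $\Sym^3\cl{E}\otimes\det\cl{E}^{-1}\otimes T_P$ (see \cite{Mir}). Let $W$ be the pushforward of this bundle to $\cl{T}$. These data present $\cl{T}$ as an open substack of a vector bundle over the classifying stack of an extension of $\GL_2\times\Gm$ by a unipotent group. So $A^*(\cl{T})$ is generated by $v_k=c_k(V)$ and $m=c_1(M)$.

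Put $h=c_1(\OO_P(1))$ and $s=c_1(\OO_{\cl{S}}(1))$. The Chern roots of $\cl{E}$ are $h$ and $2h-v_1+m$. The curve has class $3s-h-m$ in $\cl{S}$, and $s$ restricts to $\psi$.

\begin{lm}\label{lm:trig}
The ring $A^*(\cl{T})$ is generated by $a$ and $\theta$. In it we have
\[m=-8a,\qquad v_1=25a,\qquad v_2=\theta+309a^2,\qquad b=5\theta+512a^2,\]
and $4a(389\theta+68233a^2)=0$.
\end{lm}
\begin{proof}
We have $\EE=V+\mathfrak{sl}(V)\cdot M$. The quadrics containing the curve are those containing the scroll, so the Clebsch--Gordan rule gives $\cl{Q}=M^2+V\cdot M$. Hence
\begin{align*}
a&=v_1+3m,& b&=3m^2+3mv_1-v_1^2+5v_2,\\
-7a&=v_1+4m,& q&=5m^2+3mv_1+v_2,
\end{align*}
which gives the four formulas. The curve contains no ruling of $\cl{S}$, so its equation is a nowhere vanishing section of a rank four bundle on $P$. The top Chern class of this bundle is
\[(2h+8a)(3h-25a)(4h-58a)(5h-91a).\]
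Since $h^2=25ah-v_2$, its pushforward to $\cl{T}$ is $207872a^3-1556av_2$. This gives the last relation.
\end{proof}

\subsection{Hyperelliptic curves}
Let $f:C\to P$ be the universal double cover over $\cl{H}$, and let $\mathfrak{g}$ be the pushforward of $T_P$ to $\cl{H}$. Write $\omega=f^*T_P^{2}\otimes L$, with $L$ a line bundle on $\cl{H}$. Put $\tau=c_1(L)$ and $u_k=c_k(\mathfrak{g})$. The main theorem of \cite{DL} says that
\begin{equation}\label{eq:H}
A^*(\cl{H})=\ZZ[\tau,u_2,u_3]/(44\tau,\ 8\tau^2-60u_2,\ 2u_3).
\end{equation}

\begin{lm}\label{lm:hyp}
In $A^*(\cl{H})$ we have
\begin{gather*}
a=5\tau,\qquad b=10\tau^2+5u_2,\qquad c=10\tau^3+15\tau u_2+u_3,\\
d=5\tau^4+15\tau^2u_2+4u_2^2,\qquad e=\tau^5+5\tau^3u_2+\tau^2u_3+4\tau u_2^2,\\
q=30\tau^2+4u_2,\qquad \eta=-(\tau^3+\tau u_2+u_3).
\end{gather*}
In particular $A^*(\cl{H})$ is generated by $a,b,c,q$.
\end{lm}
\begin{proof}
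Let $F=\Sym^2\mathfrak{g}-1$, so that $\EE=F\cdot L$. The conormal bundle of $\cl{H}$ is the anti-invariant part of $\EE_2$, which is $\mathfrak{g}\cdot L$. By Clebsch--Gordan, $\cl{Q}=(F+1)L^2-\mathfrak{g}\cdot L$.

The ring $A^*_{\mathrm{PGL}_2}=\ZZ[u_2,u_3]/(2u_3)$ (see \cite{Pan}) injects into the product of the Chow rings of a maximal torus and of the Klein four-group. Restricting to these two subgroups we find $c_\bullet(F)=1+5u_2+u_3+4u_2^2$. All the formulas follow.
\end{proof}

\section{The Chow ring of $\cl{M}_5$: generators and first relations}\label{sec:gen}
\noindent
The relations of this section come from one identity on the universal curve, which refines Mumford's observation that $\EE\to\omega$ is surjective.

\subsection{An identity on the universal curve}
We also denote by $i$ the inclusion $\cl{C}|_{\cl{T}}\hookrightarrow\cl{C}|_{\cl{N}}$. Let $\cl{L}$ be the restriction of $\omega_{\cl{S}/\cl{T}}$ to $\cl{C}|_{\cl{T}}$, and put $l=c_1(\cl{L})=h+m-2\psi$. Define the virtual bundle
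\[\cl{K}=\EE_2+\EE\cdot\EE^\vee-1-\cl{Q}\cdot\EE_2^\vee .\]

\begin{lm}\label{lm:identity}
Over $\cl{N}$ we have:
\begin{enumerate}
\item $\EE=\omega+\omega^2+\cl{Q}\cdot\omega^{-1}+i_*\cl{L}$ in the $K$-theory of $\cl{C}$;
\item $\cl{K}=i_*(W^\vee-1)$;
\item $c_3(\cl{Q}^\vee(2))=[\cl{C}]+[\cl{S}]$ in $A^3(\PP(\EE))$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $N$ be the normal bundle of $\cl{C}\subset\PP(\EE)$. The Euler and conormal sequences give $\EE=\omega+\omega^2+N^\vee(1)$. The natural map $\cl{Q}\otimes\omega^{-1}\to N^\vee(1)$ degenerates exactly over $\cl{T}$. Its determinant has class $a-q_1=8a=[\cl{T}]$, so it vanishes to order one. The cokernel is then a line bundle on $\cl{C}|_{\cl{T}}$. It surjects onto $N_{\cl{C}/\cl{S}}^\vee(1)=\cl{L}$, which proves (1).

By Serre duality on the scroll, $R\pi_*\cl{L}=1-W^\vee$. Pushing forward (1) we get (2).

Finally, the quadrics cut out $\cl{C}\cup\cl{S}$, which has codimension $3$. So $c_3(\cl{Q}^\vee(2))=[\cl{C}]+n[\cl{S}]$ for some $n$. Multiplying by the square of the hyperplane class and pushing forward we get $36a=12a+24na$. Hence $n=1$.
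\end{proof}

By (1), we have $(1+\psi)(1+2\psi)\,c_\bullet(\cl{Q}\cdot\omega^{-1})=c_\bullet(\EE)\bigl(1-i_*\frac{1}{1+l}\bigr)$. In degrees $2$ and $3$ this reads
\begin{align}
b&=q+q_1\psi-4\psi^2+i_*(a-l),\label{eq:E2}\\
c&=r+2q\psi-3q_1\psi^2+2\psi^3+i_*(b-al+l^2).\label{eq:E3}
\end{align}
In degree $4$, and over $\cl{U}$, it reads $d=3r\psi-q\psi^2-a\psi^3+3\psi^4$.

\subsection{Relations on $\cl{U}$}
Over $\cl{U}$, lemma \ref{lm:identity}(3) expresses the kappa classes as elements of $A^*_G$:
\begin{equation}\label{eq:kappa}
\sum_{k\geq0}\kappa_kz^k=\frac{8-4az+2qz^2-rz^3}{1-az+bz^2-cz^3+dz^4-ez^5}.
\end{equation}
Thus $\kappa_1=4a$, $\kappa_2=4a^2-8b+2q$ and $\kappa_3=4a^3-12ab+8c+2aq-r$. Multiplying the three identities above by powers of $\psi$ and pushing forward, we see that the following polynomials vanish on $\cl{U}$, where $\kappa_{-1}=0$:
\begin{align*}
\rho_k&=(q-b)\kappa_{k-2}+a\kappa_{k-1}-4\kappa_k &&(k\geq1),\\
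\rho'_k&=(r-c)\kappa_{k-3}+2q\kappa_{k-2}-3a\kappa_{k-1}+2\kappa_k &&(k\geq2),\\
\rho''_3&=24r-q\kappa_1-a\kappa_2+3\kappa_3 .
\end{align*}
Explicitly, $\rho_1=-8a$, $\rho_2=24b-12a^2$ and
\begin{gather*}
\rho_3=-12a^3+36ab-2aq-32c+4r,\qquad \rho_3'=-4a^3+6aq+8c+6r,\\
\rho_3''=8a^3-28ab+24c+21r .
\end{gather*}

By lemma \ref{lm:identity}(2), all Chern classes of $\cl{K}$ vanish on $\cl{U}$. They are computed in $A_G^*$ from $\EE_2=\Sym^2\EE-\cl{Q}$, using $2p_k(\Sym^2\EE)=p_k(\EE\otimes\EE)+2^kp_k(\EE)$. We find
\begin{equation}\label{eq:K}
\begin{aligned}
c_1(\cl{K})&=8a,\qquad\qquad c_2(\cl{K})=36a^2-4b-10q,\\
p_3(\cl{K})&=26a^3-90ab+108c+12aq-48r,\\
p_4(\cl{K})&=4(-5a^4+16a^2b-ac-8b^2+16d+16a^2q-42bq+q^2+2ar),\\
p_5(\cl{K})&=420e-540cq+(\text{other monomials}).
\end{aligned}
\end{equation}

\begin{lm}\label{lm:low}
\hspace{1pt}
\begin{enumerate}
\item The ring $A^*(\cl{U})\otimes\Zh$ is generated by $q$. In particular it vanishes in odd degrees.
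\item In $A^*(\cl{U})\otimes\Zt$ we have $8a=0$, $8b=4a^2$, $2q=4b$, $4c+2a\beta=0$ and $r=0$.
\end{enumerate}
\end{lm}
\begin{proof}
With $2$ inverted we have $a=0$ and $4b=-10q$. The relations $\rho_3,\rho_3',\rho_3''$ give $c=r=0$. The relations $\rho_4$ and $\rho_5$ express $32d$ and $32e$ in terms of classes of lower degree. This proves (1).

In (2), the first two relations come from $\rho_1$ and $\rho_2$. They imply $16b=0$, so $c_2(\cl{K})=0$ gives $10q=4b=20b$. It follows that $4a^3=8ab=4aq=0$. Now $7p_3(\cl{K})+16\rho_3''$ reduces to $2a\beta+1140c$. Multiplying by $4$ we get $16c=0$, hence $4c+2a\beta=0$ and $8c=4ab$. Finally $\rho''_3$ reduces to $21r$.
\end{proof}

\begin{prop}\label{pr:gen}
The ring $A^*(\cl{M})$ is generated by $a,b,c,d,e,q,\eta$, and the ring $A^*(\cl{M})\otimes\Zh$ by $a,\theta,\eta$. We have
\[A^*(\cl{N})=A^*(\cl{M})/(\eta),\qquad A^*(\cl{U})=A^*(\cl{N})/(8a).\]
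Moreover, in $A^2(\cl{M})$,
\[12(a^2-2b)=0,\qquad 10(q-2b-28a^2)=0,\qquad \kappa_2=2q-8b-44a^2 .\]
\end{prop}
\begin{proof}
By lemmas \ref{lm:trig}, \ref{lm:hyp} and \ref{lm:low}, the classes $a,\dots,e,q$ generate the ring of each stratum, and $a,\theta$ suffice when $2$ is inverted. The first statements follow from the localization sequence and the projection formula.

The kernel of $A^2(\cl{M})\to A^2(\cl{U})$ is generated by $8a^2$, so it is torsion-free. The three relations hold rationally by \eqref{eq:rat}. They hold on $\cl{U}$ because of $\rho_2$, $\rho_2+c_2(\cl{K})$ and \eqref{eq:kappa} respectively. Hence they hold on $\cl{M}$.
\end{proof}

\section{Complete intersections: computations with $\Zt$-coefficients}\label{sec:two}
\noindent
In this section all Chow rings are tensored with $\Zt$. Let $S=\Zt[a,b,c,d,e,q]$, and let $I$ be the kernel of the surjection $S\to A^*(\cl{U})$. Let $J\subset S$ be the ideal generated by
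\begin{equation}\label{eq:J}
\begin{gathered}
8a,\quad 8b-4a^2,\quad 2q-4b,\quad 4c+2a\beta,\\
4b^2,\quad q^2,\quad a\gamma,\quad 8d-q\beta,\quad 4bc,\quad 4e,\quad 4ad-q\gamma,\\
a(e+ad+a^3\beta),\quad q(e+ad)-4cd,\quad 2\Delta .
\end{gathered}
\end{equation}

\begin{prop}\label{pr:U}
We have $I=J$.
\end{prop}

We construct five tests in the first two subsections, and deduce that $I\subset J$ in the third. In the last one we produce enough relations to get equality.

\subsection{Diagonal subgroups}
Let $T\subset G$ be the diagonal torus, for a basis $x_0,\dots,x_4$ of $E$ and a basis of $Q$.

\begin{lm}\label{lm:fixed}
Let $\mu_4^n\to T$ be a homomorphism, and let $H$ be the image of $\mu_2^n$. Suppose that each of the $n$ factors $\mu_4$ fixes some point of $U^H$. Then the restriction $A_G^*\to(\ZZ/4)[t_1,\dots,t_n]$ factors through $A^*(\cl{U})$.
\end{lm}
\begin{proof}
The set $U^H$ is open in a representation $V$ of $T/H$. By \cite[theorem 2.1]{Bri}, the kernel of $A_T^*\to A^*_T(U^H)$ is generated by the classes of the $T$-invariant subvarieties $Z\subset V\setminus U^H$. It is enough to show that these classes map to zero.

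If $Z$ has codimension $j$, its class is a form of degree $j$ in characters of $T/H$. Such a character is divisible by $2$ on $\mu_4^n$, so $[Z]$ maps to zero for $j\geq2$. If $j=1$, then $[Z]$ is the weight of an equation of $Z$. This equation does not vanish on $U^H$, so its weight is trivial on every subgroup that fixes a point of $U^H$. Hence it is trivial on $\mu_4^n$.
\end{proof}

We now define four homomorphisms $\varphi_1,\dots,\varphi_4$ on $S$, which vanish on $I$ by construction. The formulas below show that they also vanish on the generators \eqref{eq:J} of $J$.

\smallskip
\emph{First test.} A general net of diagonal quadrics is in $U$. It is fixed by the sign changes of determinant one, acting trivially on $Q$. We obtain $\varphi_1:S\to\FF_2[t_1,\dots,t_4]$, with kernel $(2,q,a)$.

\smallskip
\emph{Second test.} Take two general diagonal quadrics and a general combination of $x_1x_2$ and $x_3x_4$. The first two define a smooth surface, on which the pencil has $16$ reduced base points. So this net is in $U$. It is fixed by the sign changes with $\epsilon_0=\epsilon_1\epsilon_2=\epsilon_3\epsilon_4$. We obtain $\varphi_2:S\to\FF_2[t_1,t_2,t_3]$, with $q\mapsto0$ and
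\[c_\bullet(\EE)\longmapsto(1+t_1)(1+t_2)(1+t_1+t_2)(1+t_3)(1+t_1+t_3).\]
The images of $a,b,d$ are algebraically independent, and the kernel of $\varphi_2$ is $(2,q,\gamma,e+ad+a^3\beta)$.

\smallskip
\emph{Third test.} The net $x_j^2-f_j(x_0,x_1)$, for $j=2,3,4$, is in $U$ when $f_2f_3f_4$ has six distinct roots. For each $j$, let a copy of $\mu_4$ act with weights $1,-1,2$ on $x_0,x_1,x_j$, and with weight $1$ on the other two variables. It acts on $Q$ as on $x_2^2,x_3^2,x_4^2$. This copy fixes the net for which $f_j=x_0x_1$ and the other two forms are $x_0^2\pm x_1^2$. The subgroup $\mu_2^3$ fixes all these nets.

Lemma \ref{lm:fixed} gives $\varphi_3:S\to(\ZZ/4)[t_1,t_2,t_3]$. After a linear change of variables, the weights of $E$ are $t_1,-t_1,t_2,t_3,-t_2-t_3$, and those of $Q$ are even. So $\varphi_3(a)=\varphi_3(q)=0$ and $\varphi_3(\Delta)$ is even. Modulo $2$ the image has dimension three, and $e^2+bce+c^2d$ is irreducible. Hence the kernel of $\varphi_3$ modulo $2$ is $(2,q,a,\Delta)$.

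\smallskip
\emph{Fourth test.} Let $\mu_4^2$ act with weights
\[(t_1,\ t_2,\ 2t_1-t_2,\ t_1+t_2,\ -t_1-t_2)\ \text{ on }E,\qquad (t_1+2t_2,\ 2t_2,\ 2t_1)\ \text{ on }Q.\]
Consider the two nets
\begin{align*}
&(x_1x_3+x_2x_4,\quad x_1^2+x_2^2+x_3x_4,\quad x_0^2-f),&& f\in\langle x_1x_2,x_3^2,x_4^2\rangle,\\
&(x_1x_3+x_2x_4,\quad x_1^2+x_2^2+x_3^2+2x_4^2,\quad x_0^2-f),&& f\in\langle x_1x_2,x_3x_4\rangle,
\end{align*}
with $f$ general. In both cases the first two quadrics define a smooth curve in $\PP^3$, because their pencil has four distinct singular members. On this curve the linear system of $f$ has no base points in the first case, and four reduced base points in the second. So $f$ has simple zeros, and both nets are in $U$.

The first net is fixed by the first factor, the second net by the second factor, and both are fixed by $\mu_2^2$. Lemma \ref{lm:fixed} gives $\varphi_4:S\to(\ZZ/4)[t_1,t_2]$. Putting $\sigma=2(t_1+t_2)^2$, we have
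\[a\mapsto-t_1,\qquad\beta\mapsto\sigma,\qquad\gamma\mapsto0,\qquad e+ad\mapsto\sigma t_1^3,\qquad q-2a^2\mapsto2t_1t_2 .\]
Modulo $2$ we have $d\mapsto t_2^2(t_1+t_2)^2$. Hence the kernel of $\varphi_4$ modulo $2$ is $(2,q,\beta,\gamma,e+ad)$.

\subsection{A theta group}
The fifth test detects classes divisible by $4$. For $F\in S$, let $\varphi_5(F)\in\Zt$ be the value of $F$ at $(a,b,c,d,e,q)=(4,6,4,1,0,4)$.

\begin{lm}\label{lm:theta}
If $F$ is homogeneous of degree $n$ and belongs to $I$ or to $J$, then $\varphi_5(F)$ is divisible by $16\gcd(n+1,4)$.
\end{lm}
\begin{proof}
The condition defines an ideal, because the variables of odd degree have values divisible by $4$ and those of degree two have even values. The generators \eqref{eq:J} take the values
\[32,\ -16,\ -16,\ 192,\ 144,\ 16,\ 272,\ -80,\ 96,\ 0,\ -256,\ 5648,\ 0,\ 64 .\]
This settles the case of $J$.

Let $L$ be a line bundle of degree $4$ on an elliptic curve $Y$, and let $\Theta$ be its theta group. It is a central extension of $Y[4]$ by $\Gm$, with commutator subgroup $\mu_4$. Let $\mathrm{res}:A^*_\Theta\to\Zt[z]$ be the restriction to the centre.

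We claim that \emph{if $n$ is odd, then $\mathrm{res}(A^n_\Theta)\subset(4z^n)$.} Suppose that $\mathrm{res}(\xi)=\nu z^n$. Pull back $\xi$ along the multiplication $\Gm\times\Theta\to\Theta$, to an element of $A^*_\Theta[z']$. The coefficient of $z'^{\,n-1}$ is in $A^1_\Theta$ and restricts to $n\nu z$. Characters of $\Theta$ are trivial on $\mu_4$, so $4$ divides $n\nu$. This proves the claim.

Let $R=H^0(L^2)$, and let $R^\circ$ be the open subset of sections with simple zeros. Let $R'\subset\Sym^2H^0(L)$ be the pencil of quadrics containing $Y\subset\PP^3$, and identify $R$ with an invariant complement of $R'$. For $f\in R^\circ$, the net $(R',x_0^2-f)$ is in $U$. The group $\Theta$ acts on $E=\CC x_0\oplus H^0(L)$ and on $Q=R'\oplus\CC$, and the determinants agree because $\omega_Y$ is equivariantly trivial. We get a morphism $[R^\circ/\Theta]\to\cl{U}$.

The centre acts with weights $(0,1,1,1,1)$ on $E$ and $(2,2,0)$ on $Q$. Therefore, if $F\in I$, then $\varphi_5(F)z^n$ is the restriction of a class in $A^n_\Theta(R)$ supported on $R\setminus R^\circ$.

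A non-zero $f\in R\setminus R^\circ$ has a unique largest divisor $D$ with $2D\leq\mathrm{div}(f)$, whose degree $k$ is between $1$ and $4$. For $k\leq3$, let $P_k$ be the bundle on the symmetric power $Y^{(k)}$ with fibres $H^0(L^2|_{2D})$. It is a quotient of $R$. Stratifying by $k$, we see that the classes supported on $R\setminus R^\circ$ are generated by
\begin{itemize}
\item the classes $\int_{Y^{(k)}}\xi\cdot c_{2k}(P_k)$, with $1\leq k\leq3$ and $\xi\in A^*_\Theta(Y^{(k)})$;
\item the classes supported on the cone $\Sigma$ formed by $0$ and by the sections with $k=4$.
\end{itemize}
We bound their restrictions in turn.

Let $k=1$ and $s=c_1^\Theta(L)$, so that $c_2(P_1)=4s^2$. The complement of the zero section of $L$ is a $\Theta$-torsor over $Y/Y[4]$. Hence $A^*_\Theta(Y)$ is generated, as a module over $\Zt[s]$, by $1$ and by the orbits of $Y[4]$, which have degree $16$. On the centre, $s$ becomes $z$ plus a class of degree $4$. The restrictions that we get in degree $n$ are $16(n+1)z^n$ and $64z^n$.

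Let $k=2,3$, and let $L^{[k]}$ be the bundle with fibres $H^0(L|_D)$. On $Y^k$ its Chern roots are $s_j-\sum_{j'<j}\delta_{j'j}$, where the $\delta_{j'j}$ are the diagonals. The Chern roots of $P_k$ are the doubles of these, each repeated twice. So $c_{2k}(P_k)=4^kc_k(L^{[k]})^2$ up to torsion, and the restrictions lie in $16\,\mathrm{res}(A^n_\Theta)$. They are divisible by $16$, and by the claim they are divisible by $64$ when $n$ is odd.

Finally, $\Sigma$ is the cone over four copies of $\PP^3$, each mapped injectively to $\PP^7$ by quadrics. A subvariety of these of dimension $j$ has degree divisible by $2^j$. The centre acts on $R$ with weight $2$, so the class of its cone is a multiple of $2^j(2z)^{7-j}$. The origin has class $(2z)^8$. So every $\Gm$-equivariant class supported on $\Sigma$ is divisible by $2^7$.
\end{proof}

\subsection{The inclusion $I\subset J$}
The four generators of $J$ of degree at most $3$ imply
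\begin{equation}\label{eq:low}
4a^3=4a^2b=8b^2=16c=0,\qquad 8c=4ab .
\end{equation}
Using the other generators, we have in $S/J$
\[4ac=0,\qquad 4c^2=2a^4\beta=0,\qquad 16d=4b\beta=0,\qquad 8bd=4a^2d=aq\gamma=0 .\]
Together with $4a^2=4q=8b$ and $4b^2=4bc=4e=0$, these show that $4(S/J)$ is generated as a $\Zt[d]$-module by $4,4a,4b,4c$.

\begin{lm}\label{lm:IJ}
We have $I\subset J$.
\end{lm}
\begin{proof}
Let $F\in I$ be homogeneous of degree $n>0$. The generators of $J$ pass all five tests, so we may compute in $S/J$.

The intersection of the kernels of $\varphi_1$ and $\varphi_2$ is $(2,q,a\gamma,a(e+ad+a^3\beta))$, so $F\in(2,q)$. In $S/J$, the elements $q^2$, $q\beta$, $q\gamma$ and $q(e+ad)$ are even, and $2q=4b$. Hence we can write
\[F=2F_1(a,b,c,d,e)+(q-2a^2)F_2(a,d)+4F_3,\]
where $F_1$ and $F_2$ matter only modulo $2$.

The test $\varphi_4$ gives $\varphi_4(F_1)+t_1t_2\,\varphi_4(F_2)=0$ in $\FF_2[t_1,t_2]$. The involution $t_2\mapsto t_1+t_2$ fixes $\varphi_4(F_1)$ and $\varphi_4(F_2)$ but not $t_1t_2$, so both terms vanish. Modulo $2$, this means that $F_2=0$ and that $F_1$ lies in the prime ideal $\mathfrak{p}=(\beta,\gamma,e+ad)$ of $\FF_2[a,b,c,d,e]$.

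The test $\varphi_3$ gives $F_1\in(a,\Delta)$. As $\Delta\in\mathfrak{p}$ and $a\notin\mathfrak{p}$, we get $F_1\in(\Delta)+a\mathfrak{p}$. But in $S/J$
\[2\Delta=0,\qquad 2a\gamma=0,\qquad 2a\beta=-4c,\qquad 2a(e+ad)=-2a^4\beta=0 .\]
So $F$ is divisible by $4$.

According to the class of $n$ modulo $4$, the element $F$ is then a scalar multiple of $4d^k$, $4ad^k$, $4bd^k$ or $4cd^k$. The values of $\varphi_5$ on these are $4,16,24,16$. By lemma \ref{lm:theta}, $F$ is a multiple of $16d^k$, $8ad^k$, $8bd^k$ or $16cd^k$. These all vanish in $S/J$, except possibly $8b$.

It remains to see that $8b\notin I$, since $16b\in J$. Rationally $8b=4a^2$ on $\cl{M}$, and this is not a $\Zt$-multiple of $8a^2$. So $8b\neq0$ on $\cl{U}$, by proposition \ref{pr:gen}.
\end{proof}

\subsection{Other relations}
We will use the Steenrod operations $P^j$ on Chow rings modulo $2$ of \cite{Bro}. They commute with pullback, so the image of $I$ in $S/2$ is stable under them. The total operation sends a Chern root $x$ to $x+x^2$. Since $r=0$, we have
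\[P^1q=aq,\qquad P^1b=ab+c,\qquad P^2c=bc+ad+e .\]

\begin{proof}[Proof of proposition \ref{pr:U}]
By lemmas \ref{lm:low} and \ref{lm:IJ}, the ideals agree in degree at most $3$. Let $n\geq4$, and assume that they agree in degree less than $n$. Let $\overline{J}_n$ be the quotient of $J_n$ by $2J_n$ and by the multiples of the generators of lower degree. It is spanned over $\FF_2$ by the generators of degree $n$. By Nakayama's lemma, it suffices to prove that $I_n\to\overline{J}_n$ is surjective.

Let $\mathrm{Gr}$ be the Grassmann bundle over $BG$ of exact sequences $0\to E'\to\EE\to E''\to0$, with $E'$ of rank $2$. It has relative dimension $6$.

\smallskip
\emph{Degree $4$.} Modulo the generators of lower degree, \eqref{eq:kappa} and \eqref{eq:low} give
\[\kappa_1=4a,\qquad\kappa_2=4b,\qquad\kappa_3=8c,\qquad\kappa_4=4ac-4b^2-8d,\]
and so $\rho_4=32d-4b^2$. As $16d\in J$, the image of $\rho_4$ in $\overline{J}_4$ is $4b^2$. The other three generators of degree $4$ are linearly independent in $S/2$, while $4b^2$ and the generators of lower degree are even. So we need three elements of $I_4$ that are independent modulo $2$.

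The first is $c_4(\cl{K})$. By \eqref{eq:K} and Newton's identities it is $a\gamma+q^2$ modulo $2$.

For the second, observe that a net in $U$ has no pencil of quadrics containing a common plane, because the curve contains no conic. Let $Q'\subset\cl{Q}$ be the universal pencil. Then the pushforward of $c_{12}(Q'^\vee\otimes\Sym^2E'')$ is in $I_4$. Modulo $2$, this Chern class is $c_2(Q')^3\,c_6(Q'^\vee\otimes\Lambda^2E'')$. The class $c_3(\Lambda^2E'')$ is the Schubert class $\sigma_{2,1}$, whose square has degree $1$ on the Grassmannian. So the pushforward along $\mathrm{Gr}$ is $c_2(Q')^3$. As $r=0$ we have $c_2(Q')^2=q\,c_2(Q')$, and $c_2(Q')$ pushes forward to $1$. We obtain $q^2$ modulo $2$.

For the third, observe that a net in $U$ has no quadric of rank at most $2$. Let $\Lambda\subset\cl{Q}$ be the universal line, and put $t=c_1(\Lambda)$. By \cite{HT}, the class of the locus of quadrics of rank at most $2$ is
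\[8(e_1e_2e_3-e_3^2-e_1^2e_4+e_1e_5),\qquad e_j=c_j(\EE\otimes\Lambda^{-1/2}).\]
Setting $a=c=d=e=0$, this becomes $12b^2t^2+35bt^4+35t^6$, which pushes forward to $12b^2-35bq+35q^2$. So we get an element of $I_4$ in which $bq$ has odd coefficient. The three elements are independent modulo $2$. In particular, the image of $I$ in $S/2$ contains $a\gamma$ and $q\beta$.

\smallskip
\emph{Degree $5$.} Modulo the generators of lower degree, $\kappa_5=8e-4ad-4bc$ and $\rho_5'=4bc+16e$. This gives the generator $4bc$. The other two generators are detected on $\overline{J}_5$ by the coefficient of $e$ modulo $8$ and by the coefficient of $cq$ modulo $2$. For $p_5(\cl{K})$ these coefficients are $4$ and $0$, by \eqref{eq:K}. Moreover $P^1(q\beta)=q\gamma$, so $I_5$ has an element in which $cq$ has odd coefficient.

\smallskip
\emph{Degrees $6$ and $7$.} The generators are detected by the coefficients of $ae$ and of $qe$ modulo $2$. These coefficients are odd in $P^2(a\gamma)$ and in $P^2(q\gamma)$ respectively.

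\smallskip
\emph{Degree $10$.} The generator $2\Delta$ is detected by the coefficient of $e^2$ modulo $4$. We use again the absence of quadrics of rank at most $2$: the pushforward of
\[c_2(E')^3\cdot c_{12}\bigl((\Sym^2\EE/\Sym^2E')\otimes\Lambda^{-1}\bigr)\]
is in $I_{10}$. Set $a=q=0$, so that $t^3=0$. Let $y_1,y_2$ be the Chern roots of $E'$, and $y_3,y_4,y_5$ those of $E''$. The class $c_{12}$ is the product of the factors $y_j+y_k-t$ with $j\leq k$ and $k\geq3$. Modulo $4$, the three factors with $j=k$ have product
\[2(y_3+y_4+y_5)t^2=2(y_1+y_2)t^2 .\]
Since $c_2(E')^3$ has degree $1$ on the Grassmannian, the pushforward is $2\prod_{j<k}(y_j+y_k)$ modulo $4$. Modulo $2$, this product is the Vandermonde determinant, which does not vanish at the fifth roots of unity. So the coefficient of $e^2$ in our relation is $2$ modulo $4$.

There are no generators in other degrees, so the proof is complete.
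\end{proof}

\section{Computations with $\ZZ[\frac12]$-coefficients}\label{sec:odd}
\noindent
In this section all Chow rings are tensored with $\Zh$. We prove part (i) of the main theorem. By proposition \ref{pr:gen}, the ring $A^*(\cl{M})$ is generated by $a,\theta,\eta$, and
\begin{equation}\label{eq:odd2}
15\theta=0,\qquad 2b=a^2+10\theta .
\end{equation}

\subsection{Cyclic covers}\label{ss:cyclic}
We need three more test homomorphisms.

\smallskip
(a) Let $f_5,f_2$ be general polynomials of degrees $5$ and $2$. The curve $y^3=f_5(x)f_2(x)^2$ is trigonal of genus five, and $\mu_3$ acts on its differentials with weights $1,1,1,-1,-1$. We get $A^*(\cl{N})\to\FF_3[t]$, with $c_\bullet(\EE)\mapsto(1+t)^3(1-t)^2$. Thus $a\mapsto t$ and $\theta\mapsto t^2$.

\smallskip
(b) Let $Y$ be an elliptic curve. For $(y_1,y_2,x)\in Y^3$, set $y_3=y_1+y_2-3x$ and $y_4=0$. Let $X\subset Y^3$ be the open subset where the $y_j$ are distinct. On $Y\times Y^3$, consider the divisors $D_1=[y_1]+[y_2]$ and $D_2=[y_3]+[y_4]$. Let $\cl{P}$ be the Poincar\'e bundle with fibres $\OO([x]-[0])$, trivialized along $y_4$.

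Over $X$ we have $\OO(D_1-D_2)\simeq\cl{P}^3$, because the two sides agree on the fibres and along $y_4$. So $\cl{P}(D_2)$ is a cube root of $\OO(D_1+2D_2)$. It defines a family of cyclic triple covers of genus five, hence a morphism $X\times B\mu_3\to\cl{M}$. The eigenbundles of $\EE$ are $\OO$ and the pushforwards $F_1,F_2$ of $\cl{P}(D_2)$ and $\cl{P}^{-1}(D_1)$, which are defined on all of $Y^3$.

Let $Z\subset Y^3$ be the curve $y_1=y_2=0$. The six divisors $y_j=y_k$ are irreducible, and have degree $0$ or $9$ on $Z$. So the degree on $Z$ defines a homomorphism $A^1(X)\to\FF_3$. On $Y\times Z$ we have $c_1(\cl{P})^2=-2$, and all other intersection numbers among $\cl{P},D_1,D_2$ are divisible by $3$. By Riemann--Roch, both $F_j$ have degree $-1$ modulo $3$ on $Z$. We obtain
\[A^*(\cl{M})\longrightarrow\FF_3[t,\varepsilon]/(\varepsilon^2),\qquad c_\bullet(\EE)\longmapsto(1-t^2)(1+\varepsilon-t^2).\]
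Thus $a\mapsto\varepsilon$ and $\theta\mapsto-t^2$.

\smallskip
(c) The curve $y^{11}=x^2(1-x)$ is trigonal of genus five, and its $\mu_{11}$-action gives $A^*(\cl{N})\to\FF_{11}[t]$. Here $\theta\mapsto0$, so lemma \ref{lm:trig} shows that
\[c_\bullet(\EE)=1+a+6a^2+10a^3+3a^4+a^5\]
in $\FF_{11}[t]$. There are no invariant differentials, so $e$ has non-zero image. Hence so has $a$.

\subsection{The relations}
Compare \eqref{eq:odd2} with lemma \ref{lm:trig}. We get $1023a^2=0$ on $\cl{T}$. The last relation of that lemma is then equivalent to $a(\theta+11a^2)=0$, as one checks at the primes $3,5,11,31$. Pushing forward, we obtain
\begin{equation}\label{eq:N}
1023a^3=0,\qquad a^2(\theta+11a^2)=0\qquad\text{in }A^*(\cl{N}).
\end{equation}

\begin{lm}\label{lm:atheta}
In $A^3(\cl{N})$ we have $a\theta=-341a^3$.
\end{lm}
\begin{proof}
We first work in $A^3(\cl{N})/\langle a^3\rangle$. This group is generated by $x=aq$, and in it $15x=0$ and $ab=5x$. We will show that $x=0$.

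In classes pushed forward from $\cl{T}$ we may set $m=v_1=0$ and $v_2=q$. Then $h^2=-q$ and $(s-h)(s-2h)=0$ on the scroll, the curve has class $3s-h$, and $l=h-2s$. It follows that on $\cl{T}$
\[\textstyle\int_{\cl{S}}s^4=-15q,\qquad\pi_*(\psi^2l)=58q,\qquad\pi_*(\psi l^2)=-88q .\]
Moreover $W$ becomes $\sum_{j=2}^5\Sym^jV$, so $p_2(W)=-138q$.

Recall that $q_1=-7a$, $[\cl{T}]=8a$, $\kappa_1=12a$, and $\kappa_2=2q-8b$ modulo $a^2$. Multiply the identity of lemma \ref{lm:identity}(3) by the fourth power of the hyperplane class, \eqref{eq:E2} by $\psi^2$, and \eqref{eq:E3} by $\psi$. Pushing forward, we get
\begin{align*}
\kappa_3&=8c-r-44ab+122aq,\\
4\kappa_3&=44ab-466aq,\\
8(c-r)&=2\kappa_3-104ab-638aq .
\end{align*}
Solving modulo $15$ gives $\kappa_3=6x$, $c=8x$ and $r=5x$.

Now apply the characteristic class $c_3-c_1c_2$ to lemma \ref{lm:identity}(2). On the left it can be computed, as a universal polynomial, from $(p_3-p_1^3)/3$. On the right we use Riemann--Roch without denominators, which gives $i_*p_2(W)$. The result is
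\[36c-16r-142ab-124aq=-1104aq .\]
Substituting, we find $478x=0$. Hence $x=0$.

So $a\theta$ is a multiple of $a^3$. It is killed by $15$ and by $1023$, hence by $3$. The homomorphism (a) sends both $a\theta$ and $a^3$ to $t^3$, and this determines the multiple.
\end{proof}

\begin{lm}\label{lm:five}
The class $e$ vanishes in $A^5(\cl{M})\otimes\ZZ_{(5)}$.
\end{lm}
\begin{proof}
Pull back to $\cl{C}$, and then to the \'etale cover of degree $1023$ parametrising the points of order two of the Jacobian. This is injective with $\ZZ_{(5)}$-coefficients, because $\pi_*\psi=8$. The family now has a section, so it carries a line bundle $\xi$ that is non-trivial on every fibre and has trivial square.

We may assume that the base is a smooth quasi-projective variety. Then $1-\xi$ is nilpotent in $K$-theory, and $(1-\xi)^{n+1}=2^n(1-\xi)$. So the difference between $\EE-1$ and $\pi_*(\omega\otimes\xi)$ is killed by a power of $2$. They therefore have the same Chern classes once $2$ is inverted, and the second is a vector bundle of rank $4$.
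\end{proof}

\begin{proof}[Proof of part \textup{(i)} of the main theorem]
We first check the relations. The kernel of $A^3(\cl{M})\to A^3(\cl{N})$ is generated by $\eta$, so it is torsion-free. The classes $3a\theta$ and $55\eta-341a^3-a\theta$ vanish on $\cl{N}$ by \eqref{eq:N} and lemma \ref{lm:atheta}, and rationally by \eqref{eq:rat}. Hence they vanish on $\cl{M}$.

On $\cl{H}$ we have $11\tau=0$ and $\tau u_2=6\tau^3$, so $\eta=4\tau^3=a^3$. This gives the relations $11a\eta$ and $\eta(\eta-a^3)$. By \eqref{eq:N}, the class $a^2(\theta+11a^2)$ is a multiple of $a\eta$, so it is enough to check its vanishing at the prime $11$. There $\theta=0$ and $341a^4=55a\eta=0$.

It remains to show that $\theta\eta=0$ at the prime $5$. There, the relations already found show that $a\cdot A^4(\cl{M})=0$, and that $A^5(\cl{M})$ is generated by $\theta\eta$ and killed by $5$. Pushing forward Mumford's relation $\psi\cdot c_5(\EE-\omega)=0$, and using $2b=a^2$, we get $\kappa_5=c\kappa_2+8e$. The Wu formula for the first Steenrod operation modulo $5$ (see \cite{Bro}) gives
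\[\kappa_1^5=P^1\pi_*(\psi^2)=\pi_*(2\psi^6-\psi^6)=\kappa_5 ,\]
so $\kappa_5=0$. By lemma \ref{lm:five} we get $c\kappa_2=0$. Now $A^3(\cl{M})\otimes\ZZ_{(5)}$ is generated by $\eta$, so $c=\frac{3}{124}\eta$. As $\kappa_2=2\theta$ modulo $a^2$, we conclude that $\theta\eta=0$.

Let $B$ be the ring presented in the theorem. We have a surjection $B\to A^*(\cl{M})$, which is an isomorphism rationally. We show that it is injective on the torsion of $B\otimes\ZZ_{(p)}$, for every odd prime $p$.
\begin{itemize}
\item For $p\neq3,5,11$ this ring is $\ZZ_{(p)}[a]/(a^4)$, which has no torsion.
\item For $p=3$ it is $\ZZ_{(3)}[a,\theta]/(3\theta,a^2(\theta-a^2))$. The torsion has $\FF_3$-basis $\theta^j$, $a\theta^j$, $a^n$, with $j\geq1$ and $n\geq4$. The homomorphism (b) detects $\theta^j$ and $a\theta^j$ and kills $a^n$, while (a) detects $a^n$.
\item For $p=5$ the torsion has $\FF_5$-basis $\theta^j$, with $j\geq1$. These classes are non-zero on $\cl{H}$, where $\theta=4u_2$.
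\item For $p=11$ the torsion has $\FF_{11}$-basis $5\eta-31a^3$, $a^n$, $a^{n-3}\eta$, with $n\geq4$. The homomorphism (c) detects $5\eta-31a^3$ and $a^n$ and kills $a^{n-3}\eta$, which is non-zero on $\cl{H}$.
\end{itemize}
Hence $B\simeq A^*(\cl{M})$. The argument shows that a class vanishes if it vanishes rationally, on $\cl{H}$, and under (a), (b), (c). The formulas for $c,d,e$ are verified in this way, using \eqref{eq:rat}, lemma \ref{lm:hyp} and the values of $c_\bullet(\EE)$ in subsection \ref{ss:cyclic}.
\end{proof}

\section{The Chow ring of $\cl{M}_5$: end of the computation}\label{sec:end}
\noindent
We return to $\Zt$-coefficients, and add the trigonal and the hyperelliptic curves to $\cl{U}$.

\begin{lm}\label{lm:NU}
The restriction $A^n(\cl{N})\to A^n(\cl{U})$ is an isomorphism for $n\geq3$.
\end{lm}
\begin{proof}
By lemma \ref{lm:trig}, it is enough to show that the kernel $K$ vanishes for $n=3$, where it is generated by $8a^3$ and $8aq$. Note that $8ab\in K$. By proposition \ref{pr:gen} we have $8a^3=2\cdot8ab$ and $8aq=2\cdot8ab+28\cdot8a^3$. So $K=2K$, and $K=0$.
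\end{proof}

\begin{lm}\label{lm:patch}
\hspace{1pt}
\begin{enumerate}
\item The kernel of $S[\eta]\to A^*(\cl{H})$ is generated by the elements \textup{(B)}.
\item The pushforward $A^*(\cl{H})\to A^{*+3}(\cl{M})$ is injective.
\item For $n\geq4$, the restriction $A^n(\cl{M})\to A^n(\cl{U})\times A^n(\cl{H})$ is injective.
\end{enumerate}
\end{lm}
\begin{proof}
By \eqref{eq:H} we have $A^*(\cl{H})=\Zt[\tau,u_2,u_3]/(4\tau,4u_2,2u_3)$. Lemma \ref{lm:hyp} becomes
\begin{gather*}
\tau=a,\qquad u_2=b+2a^2,\qquad u_3=c+ab,\\
q=2a^2,\qquad \eta=\gamma,\qquad d=-a^2\beta,\qquad e=-a^2\eta .
\end{gather*}
This proves (1).

In positive degree, $A^*(\cl{H})$ injects into $(\ZZ/4)[\tau,u_2]\times\FF_2[\tau,u_2,u_3]$. The top Chern class of the normal bundle is $-(\tau^3+\tau u_2+u_3)$, which is not a zero-divisor in either factor. By the self-intersection formula, a non-zero class of positive degree on $\cl{H}$ stays non-zero when it is pushed forward and restricted back. With lemma \ref{lm:NU} this gives (3). It also gives (2), since $\eta$ is not torsion.
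\end{proof}

\begin{proof}[Proof of part \textup{(ii)} of the main theorem]
Let $J'\subset S$ be the ideal obtained by setting $\eta=0$ in the elements (A). We claim that $J'$ contains all multiples of $8a$ of degree at least $3$. Modulo $J'$ we have $4a^3=8ab$, $4c=2a^3-2ab$ and $40c=12ab$. These give $8ab=4a^3=0$, and then $8aq=0$. Moreover
\[8ac=-8a^4=0,\qquad 8ad=2q\gamma=4b\gamma=0,\qquad 8ae=0 .\]
This proves the claim. Comparing with \eqref{eq:J} and \eqref{eq:low}, we also see that $J=J'+(8a)$.

In particular the elements (A) vanish on $\cl{U}$, by proposition \ref{pr:U}. We show that they vanish on $\cl{M}$. For those of degree $2$ this is proposition \ref{pr:gen}. Those of degree $3$ are multiples of $\eta$ by lemma \ref{lm:NU}, and they are torsion by \eqref{eq:rat}, so they are zero. For the others, by lemma \ref{lm:patch}(3) it is enough to restrict to $\cl{H}$. There $4$ kills all classes of positive degree, and
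\[q=2a^2,\qquad\eta=\gamma,\qquad2c=2ab,\qquad2\gamma=2a\beta,\qquad d=-a^2\beta,\qquad e=-a^2\gamma .\]
Substituting, each of them gives zero. The products of $\eta$ with the elements (B) vanish by the projection formula.

Let $B'$ be the ring presented in the theorem. We have a surjection $B'\to A^*(\cl{M})$. The induced map $B'/(\eta)=S/J'\to A^*(\cl{N})$ is injective. Indeed, by proposition \ref{pr:U} its kernel lies in $J/J'$. This module is spanned by $8a$ and $8a^2$, which are not torsion on $\cl{N}$.

So the kernel of $B'\to A^*(\cl{M})$ lies in $\eta B'$. By lemma \ref{lm:patch}(1), multiplication by $\eta$ gives a surjection $A^*(\cl{H})\to\eta B'$. Its composition with $B'\to A^*(\cl{M})$ is the pushforward, which is injective by lemma \ref{lm:patch}(2). Hence $B'\simeq A^*(\cl{M})$.
\end{proof}

An abelian group injects into the product of its tensor products with $\Zt$ and with $\Zh$. Together with proposition \ref{pr:gen}, this completes the proof of the main theorem. We record some consequences, now with integral coefficients.

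\begin{cor}\label{cor:groups}
The ring $A^*(\cl{M}_5)$ cannot be generated by fewer than seven elements. We have
\[A^2(\cl{M}_5)\simeq\ZZ\oplus\ZZ/2\oplus\ZZ/60,\qquad A^3(\cl{M}_5)\simeq\ZZ\oplus(\ZZ/2)^2\oplus\ZZ/4\oplus\ZZ/132 .\]
For $n\geq4$ the group $A^n(\cl{M}_5)$ is finite and killed by $2640$. Its odd part is $(\ZZ/33)^2$ for $n$ odd and $(\ZZ/33)^2\oplus\ZZ/5$ for $n$ even. Every positive power of $\lambda_4$ has order $2640$.
\end{cor}
\begin{proof}
The linear terms of the relations in (ii) are all even, which gives the first statement. The groups are read off from the two presentations. The ring $S/J$ is killed by $16$ in positive degree, so lemma \ref{lm:patch}(3) gives the bound $2640=16\cdot165$. The order of $d^k$ is divisible by $16$ by lemma \ref{lm:theta}. It is divisible by $3$, $5$ and $11$ by restriction to $\cl{H}$, using lemma \ref{lm:hyp}.
\end{proof}

\end{document}
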